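\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\fdn}{\mathrm{fdim}_{\mathrm{nuc}}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Cs}{$\mathrm{C}^*$}

\begin{document}

\title{Sum theorems for nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the nuclear dimension of an extension of separable \Cs-algebras is at most the sum of the nuclear dimensions of the ideal and the quotient. It equals their maximum if the quotient is type I, if the ideal has real rank zero, or if the extension is full with stable ideal and $\cO_\infty$-stable quotient. As an application, every graph \Cs-algebra has nuclear dimension at most one.
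\end{abstract}

\maketitle

\section*{Introduction}

Nuclear dimension measures the number of colours needed in completely positive finite-dimensional approximations of a \Cs-algebra. When Winter and Zacharias introduced it (\cite{WZ10}), they showed that every extension $0\to J\to A\to B\to 0$ satisfies
\begin{equation}\label{eq:WZ}
\max(\dn(J),\dn(B))\le \dn(A)\le \dn(J)+\dn(B)+1 .
\end{equation}
These have remained the best bounds valid for all extensions (see \cite{EFS26}). For separable commutative algebras the lower bound is attained, by the sum theorem for covering dimension. It is an open question (\cite{ENSW}, \cite[Problem~LXXXII]{STW}) whether one always has
\begin{equation}\label{eq:max}\tag{$\dagger$}
\dn(A)=\max(\dn(J),\dn(B)).
\end{equation}

Brake and Winter verified \eqref{eq:max} for the Toeplitz algebra (\cite{BW19}). Their work was extended to the Cuntz--Toeplitz algebras (\cite{Ea20}) and to essential extensions of $C(X)$ by the compact operators (\cite{GT22}) or by a stable Kirchberg algebra (\cite{ENSW}). Evington proved that $\dn(A)\le\dn(J)+1$ when the extension is full, $J$ is stable, and $B$ is nuclear and $\cO_\infty$-stable (\cite{Ev22}). The most general result so far is due to Evington, Faurot and Schafhauser (\cite[Theorem~C]{EFS26}). For full extensions with stable ideal they obtain
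\begin{equation}\label{eq:EFS}
\dn(A)\le\max(\dn(J)+1,\fdn(B)),
\end{equation}
where $\fdn$ is their \emph{faithful nuclear dimension} (Definition~\ref{def:fdim}). They remove the $+1$ when $J$ is a stable Kirchberg algebra.

Our first result lowers the upper bound in \eqref{eq:WZ}, with no hypothesis on the extension.

\begin{theorem}\label{thm:sum}
Every extension $0\to J\to A\to B\to0$ of separable \Cs-algebras satisfies
\[
\dn(A)\le\dn(J)+\dn(B).
\]
\end{theorem}

Separable nuclear $\cO_\infty$-stable algebras have nuclear dimension at most one (\cite[Theorem~A]{BGSW}). So both fullness and stability can be dropped from the theorem of \cite{Ev22}. Our second result gives the optimal bound in three situations, which place a condition on the quotient, on the ideal, and on the extension respectively. We write $\dr$ for decomposition rank.

\begin{theorem}\label{thm:max}
Let $0\to J\to A\to B\to0$ be an extension of separable \Cs-algebras.
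\begin{enumerate}[(i)]
\item We always have $\dn(A)\le\max(\dn(J),\dr(B))$.
\item If $J$ has real rank zero, then \eqref{eq:max} holds.
\item If the extension is full and $J$ is stable, then
\[
\dn(A)\le\max(\dn(J),\fdn(B)).
\]
If in addition $B$ is non-zero, nuclear and $\cO_\infty$-stable, then $\dn(A)=\max(\dn(J),1)$.
\end{enumerate}
\end{theorem}

Part (ii) contains the results of \cite{BW19,Ea20,GT22,ENSW} mentioned above. Part (iii) removes the $+1$ from \eqref{eq:EFS} and gives the exact value in the setting of \cite{Ev22}. Since no colours are lost, these results can be iterated along a composition series.

\begin{corollary}\label{cor:typeI}
Let $B$ be a separable type I \Cs-algebra. Then \eqref{eq:max} holds for every separable extension with quotient $B$. Moreover, for any composition series $(B_\alpha)$ of $B$ with continuous trace subquotients,
\[
\dn(B)=\sup_\alpha\,\dim \mathrm{Prim}(B_{\alpha+1}/B_\alpha).
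\]
\end{corollary}

\begin{corollary}\label{cor:graph}
For every countable directed graph $E$, we have $\dn(C^*(E))\le1$.
\end{corollary}

Corollary~\ref{cor:graph} answers \cite[Problem~LXXXIII]{STW}. The previous general bound was two. The bound one was known for a class of graphs that includes those with Condition~(K) (\cite[Theorems~A and~B]{EFS26}).

We do not prove \eqref{eq:max} in general. By Theorem~\ref{thm:sum}, the first undecided case is $\dn(J)=\dn(B)=1$, where $\dn(A)\in\{1,2\}$. We also do not know whether \eqref{eq:max} holds for all extensions with $\cO_\infty$-stable quotient.

The proofs of Theorem~\ref{thm:sum} and Theorem~\ref{thm:max}(i),(ii) imitate a familiar argument in topology (compare the saturated unions of \cite{BD01}). One covers a closed set, covers its complement much more finely, and merges each small set into a large set of the same colour whenever the two meet. Here we approximate $B$ first and $J$ afterwards. Each matrix algebra used for $J$ is then cut by a projection, and one piece is merged with the approximation of $B$. The projection comes from Lin's theorem on almost commuting matrices (\cite{Li97}), which Brake and Winter were the first to apply to this problem.

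For Theorem~\ref{thm:max}(iii) we follow \cite{Ea20,Ev22,EFS26} in letting one colour of the quotient absorb the region between the ideal and the quotient. In those papers, this colour is then unavailable for the ideal. We show, by a rotation argument, that the absorption leaves the ideal untouched, so the colour can be used there as well.

\subsection*{Structure of paper}
Section~\ref{sec:prelim} collects notation and background. Section~\ref{sec:cut} develops the cutting and merging technique, and Section~\ref{sec:absorb} proves the absorption result. Theorems~\ref{thm:sum} and~\ref{thm:max} are proved in Section~\ref{sec:main}, and the corollaries in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $0\to J\to A\xrightarrow{\pi}B\to0$ is an extension of separable \Cs-algebras. It is \emph{full} if its Busby invariant sends every non-zero element of $B$ to a full element of $M(J)/J$. We write $A^\sim$ for the forced unitisation, $\precsim$ for Cuntz subequivalence, and $a\approx_\epsilon b$ for $\|a-b\|\le\epsilon$.

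Ultrapowers $A_\omega$ and ultraproducts $\prod_\omega A_i$ are taken along a fixed free ultrafilter $\omega$ on $\N$, and $A\subseteq A_\omega$ via constant sequences. The induced map $\pi_\omega\colon(A^\sim)_\omega\to(B^\sim)_\omega$ has kernel $J_\omega$. By the \emph{$\epsilon$-test} we mean Kirchberg's diagonal argument \cite[Lemma~A.1]{Ki06}.

\subsection{Order zero maps}
A completely positive (c.p.) map has \emph{order zero} if it preserves orthogonality of positive elements. Let $\phi\colon D\to C$ be a completely positive contractive (c.p.c.) order zero map with $D$ unital. By \cite{WZ09}, there is a supporting $^*$-homomorphism $\varrho_\phi\colon D\to C^{**}$ commuting with $\phi(1)$ such that $\phi=\phi(1)\varrho_\phi$. Hence
\begin{equation}\label{eq:oz}
\phi(dd')=\varrho_\phi(d)\phi(d')=\phi(d)\varrho_\phi(d'),\qquad \phi(d)\phi(d')=\phi(1)\phi(dd').
\end{equation}
For a positive contraction $k\in C_0(0,1]$, the map $k(\phi)=k(\phi(1))\varrho_\phi$ is again a c.p.c.\ order zero map into $C$. For any $D$, c.p.c.\ order zero maps on $D$ correspond to $^*$-homomorphisms on $C_0(0,1]\otimes D$. If $D$ is finite dimensional, then they lift along surjective $^*$-homomorphisms (\cite[Proposition~1.2.4]{Wi09}).

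The next lemma is a form of Arveson's Radon--Nikodym theorem.

\begin{lemma}\label{lem:RN}
Let $D\subseteq C$ be \Cs-algebras and let $\theta^0,\dots,\theta^n\colon D\to C$ be c.p.\ maps whose sum is the inclusion. Then $\theta^j(xy)=\theta^j(x)y=x\theta^j(y)$ for all $x,y\in D$.
\end{lemma}

\begin{proof}
Represent $C$ faithfully and take Stinespring dilations $\theta^j=V_j^*\rho_j(\cdot)V_j$. Put $T_j=\rho_j(xy)V_j-\rho_j(x)V_jy$. Expanding gives $\sum_jT_j^*T_j=0$. So $V_j^*T_j=0$, which is the first identity. The second follows by taking adjoints.
\end{proof}

\subsection{Nuclear dimension}
A $^*$-homomorphism $A\to C$ has \emph{nuclear dimension} at most $n$ if it is a point-norm limit of maps $\sum_{j=0}^n\eta^j\sigma^j$, where $\sigma^j\colon A\to F^j$ is c.p.c., $F^j$ is finite dimensional, and $\eta^j\colon F^j\to C$ is c.p.c.\ order zero. Taking the identity map defines $\dn(A)$. Requiring also that $\|\sum_j\eta^j(1)\|\le1$ defines $\dr(A)$ (\cite{KW04}). We use the following facts.
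\begin{enumerate}[(N1)]
\item Nuclear dimension is Morita invariant. It does not increase on passing to quotients, hereditary subalgebras or inductive limits (\cite[Section~2]{WZ10}).
\item $\dn(A^\sim)=\dn(A)$ and $\dr(A^\sim)=\dr(A)$ (\cite[Remark~2.11]{WZ10}, \cite[Proposition~3.11]{KW04}).
\item $\dn(A)$ equals the nuclear dimension of the corner embedding $A\to A\otimes\K$ (\cite[Proposition~1.6]{BGSW}).
\item In the definition of $\dn(A)$, the maps $\sigma^j$ can be taken to be asymptotically order zero (\cite[Proposition~3.2]{WZ10}). Thus $\|\sigma^j(x)\sigma^j(yz)-\sigma^j(xy)\sigma^j(z)\|$ can be made arbitrarily small on any finite set.
\end{enumerate}
In proving our upper bounds we may assume that $J$ and $B$ have finite nuclear dimension, and we do so until the end of Section~\ref{sec:main}. Then $A$ is nuclear, so c.p.c.\ maps from $A$ into an ultraproduct have c.p.c.\ lifts (\cite{CE76}).

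Call a map $A\to A_\omega$ \emph{monochrome} if it is induced by a sequence of compositions $A\to F_i\to A$, with $F_i$ finite dimensional, the first map c.p.c., and the second c.p.c.\ order zero. If the inclusion $A\subseteq A_\omega$ is a point-norm limit of sums of $n+1$ monochrome maps, then $\dn(A)\le n$.

We use faithful nuclear dimension in the following form.

\begin{definition}[{cf.\ \cite{EFS26}}]\label{def:fdim}
Write $\fdn(B)\le n$ if the inclusion $B\subseteq B_\omega$ is a sum of monochrome maps $\vartheta^0,\dots,\vartheta^n$ such that the $^*$-homomorphism $C_0(0,1]\otimes B\to B_\omega$ corresponding to $\vartheta^0$ is injective. (Each $\vartheta^j$ has order zero by Lemma~\ref{lem:RN}.)
\end{definition}

The approximations constructed in \cite{BGSW} give $\fdn(B)=1$ for every non-zero separable nuclear $\cO_\infty$-stable $B$; see \cite[Section~2]{EFS26}.

\subsection{Quasicentral approximate units}\label{sec:cutoff}
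Fix an approximate unit $(k_\lambda)_{\lambda\in\N}$ for $J$ that is quasicentral in $A$ (\cite{Ar77}). Let $S\subseteq(A^\sim)_\omega$ be a separable \Cs-subalgebra, and put $h_i=k_{\lambda(i)}$. If each $\lambda(i)$ is large enough, then $h=(h_i)_i\in J_\omega$ commutes with $S$ and acts as a unit on $S\cap J_\omega$. We call such an $h$ a \emph{cut-off} for $S$. If $\varphi\colon[0,1]\to[0,1]$ is continuous and $\varphi(1)=0$, then $\varphi(h)$ annihilates $S\cap J_\omega$, so
\begin{equation}\label{eq:cutoff}
\|\varphi(h)d\|\le\|\pi_\omega(d)\|,\qquad d\in S.
\end{equation}

\section{Cutting and merging}\label{sec:cut}

We begin with approximations of the ideal that are exact on a prescribed separable subalgebra of the ultrapower.

\begin{proposition}\label{prop:ideal}
Suppose $\dn(J)\le m$. Let $D$ be a separable unital \Cs-subalgebra of $(A^\sim)_\omega$, or of $A_\omega$ if $A$ is unital. Let $c=(c_i)_i$ be a central element of $D$, where the $c_i\in J$ are positive contractions.

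Then for $0\le j\le m$ there are an ultraproduct $G^j=\prod_\omega G^j_i$ of finite-dimensional \Cs-algebras, a c.p.c.\ order zero map $\Psi^j\colon D\to G^j$, and a map $\gamma^j\colon G^j\to J_\omega$ induced by c.p.c.\ order zero maps $\gamma_i^j\colon G_i^j\to\overline{c_iJc_i}$, with the following properties for $d\in D$ and $x\in G^j$.
\begin{enumerate}[(a)]
\item The elements $s^j=\gamma^j\Psi^j(1)$ sum to $c$, and $\gamma^j\Psi^j(d)=s^jd=ds^j$.
\item $\gamma^j(x\Psi^j(d))=\gamma^j(x\Psi^j(1))\,d$ and $\gamma^j(\Psi^j(d)x)=d\,\gamma^j(\Psi^j(1)x)$.
\item $\Psi^j(1)^2\le\Psi^j(c)$.
\end{enumerate}
If $J$ has real rank zero, the $\gamma_i^j$ can be taken to be $^*$-homomorphisms.
\end{proposition}

\begin{proof}
Put $J_i=\overline{c_iJc_i}$, so that $\dn(J_i)\le m$. The ideal $I=\overline{cD}$ of $D$ lies in $\prod_\omega J_i$. Choose representing sequences for a dense sequence in $I$. Apply (N4) to $J_i$, with tolerance $1/i$, for the $i$-th coordinates of the first $i$ of them. This gives maps $\psi^j_i\colon J_i\to G^j_i$ and $\gamma_i^j\colon G_i^j\to J_i$ such that the induced maps $\psi^j\colon I\to G^j$ are c.p.c.\ order zero and $\sum_j\gamma^j\psi^j$ is the inclusion of $I$.

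Set $\Psi^j(d)=\psi^j(cd)$, which is c.p.c.\ order zero. Lemma~\ref{lem:RN} gives
\[
\gamma^j\Psi^j(d)=\gamma^j\psi^j(c^{1/2})\,c^{1/2}d=\gamma^j\psi^j(c)\,d=s^jd,
\]
and likewise on the other side. This proves (a). Multiplying (a) on the left or right by $\varrho_{\gamma^j}(x)$ gives (b). The Schwarz inequality for $\psi^j$ gives (c).

Now suppose that $J$ has real rank zero. We make the maps $\gamma=\gamma_i^j$ discrete, as in \cite{Wi05}. For each simple summand of $G_i^j$, with matrix units $e_{ab}$, approximate $\gamma(e_{11})$ within $1/i$ by $\sum_l\lambda_lp_l$. Here $\lambda_l\in[0,1]$, and the $p_l$ are orthogonal projections in the hereditary subalgebra generated by $\gamma(e_{11})$. The formulas $e_{ab}\mapsto\varrho_\gamma(e_{a1})p_l\varrho_\gamma(e_{1b})$ define pairwise orthogonal $^*$-homomorphisms into $J_i$.

Hence $\gamma$ is within $1/i$ of a composition $\gamma'\Lambda$. The map $\Lambda$ is given on each summand by $x\mapsto(\lambda_lx)_l$, so it is c.p.c.\ order zero, and $\gamma'$ is a $^*$-homomorphism on a finite-dimensional algebra. Replace $(\psi^j_i,\gamma^j_i)$ by $(\Lambda\psi^j_i,\gamma')$.
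\end{proof}

Lin's theorem (\cite{Li97}) says that commuting self-adjoint elements $a,b$ of an ultraproduct of finite-dimensional \Cs-algebras lift to commuting self-adjoint pairs. We need a version in which one of the two is replaced by an order zero map.

\begin{proposition}\label{prop:Lin}
Let $F$ and $G_i$ be finite-dimensional \Cs-algebras, and put $G=\prod_\omega G_i$. Let $\mu\colon F\to G$ be c.p.c.\ order zero, and let $y\in G$ be a positive contraction commuting with $\mu(F)$. Then $\mu$ and $y$ lift to c.p.c.\ order zero maps $\mu_i\colon F\to G_i$ and positive contractions $y_i\in G_i$ such that $y_i$ commutes with $\mu_i(F)$.
\end{proposition}

\begin{proof}
Lift $\mu$ to c.p.c.\ order zero maps. Let $\varrho_i\colon F\to G_i$ be their supporting $^*$-homomorphisms, and put $\varrho=(\varrho_i)_i$ and $r=\mu(1)$. Let $e^l_{ab}$ be matrix units for $F$.

The elements $\mu(e_{11}^l)$ and $\mu(e_{11}^l)y$ are commuting self-adjoint elements of $\prod_\omega\varrho_i(e^l_{11})G_i\varrho_i(e^l_{11})$. By Lin's theorem, they lift to commuting self-adjoint elements $u_{l,i}$ and $v_{l,i}$ of these corners. We may assume $0\le u_{l,i}\le1$. Put
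\[
r_i=\sum_{l,a}\varrho_i(e^l_{a1})u_{l,i}\varrho_i(e^l_{1a}),\qquad
r_i'=\sum_{l,a}\varrho_i(e^l_{a1})v_{l,i}\varrho_i(e^l_{1a}).
\]
These commute with each other and with $\varrho_i(F)$. They represent $r$ and $ry$, because
\[
\varrho(e^l_{a1})\mu(e^l_{11})y\varrho(e^l_{1a})=y\mu(e^l_{a1})\varrho(e^l_{1a})=y\mu(e^l_{aa}).
\]

Fix $\delta>0$ and put $k(t)=1/\max(t,\delta)$. Let $p_i$ be the spectral projection of $r_i$ for $(\delta,1]$. Then $p=(p_i)_i$ commutes with $r$ and $ry$, and $p=pk(r)r$. Therefore $py=pk(r)(ry)=yp$. Choose a self-adjoint lift $(y_i')_i$ of $y$, and set
\[
\mu_i^\delta=p_ir_i\varrho_i,\qquad y_i^\delta=p_ik(r_i)r_i'+(1-p_i)y_i'(1-p_i).
\]
Then $\mu_i^\delta$ is c.p.c.\ order zero and its range commutes with $y_i^\delta$. The sequence $(y_i^\delta)_i$ represents $y$, and $(\mu_i^\delta)_i$ induces a map within $\delta$ of $\mu$. Let $\delta\to0$ by a diagonal argument, and truncate the spectra of the resulting lifts of $y$ to $[0,1]$.
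\end{proof}

Given such lifts, any sequence of joint spectral projections of $y_i$ and $\mu_i(1)$ defines a projection in $G$ that commutes with $y$ and $\mu(F)$. We denote these projections by their defining conditions. For example, $q=[y>\delta]$ satisfies $qy\ge\delta q$ and $\|(1-q)y\|\le\delta$.

The last result of this section puts two orthogonal pieces into one colour.

\begin{lemma}\label{lem:merge}
Let $\gamma\colon G\to J_\omega$ be one of the maps in Proposition~\ref{prop:ideal}, and let $q\in G$ be a projection. Let $F$ be finite dimensional, and let $\nu\colon F\to A_\omega$ be c.p.c.\ order zero with $\nu(1)\gamma(q)=0$. Then $\nu\sigma+\gamma\psi$ is monochrome for all c.p.c.\ maps $\sigma\colon A\to F$ and $\psi\colon A\to qGq$.
\end{lemma}

\begin{proof}
Lift $q$ to projections $q_i$ and $\nu(1)$ to positive contractions $n_i$. Put $b_i=\gamma_i(q_i)$ and $\delta_i=\|b_in_i\|^{1/2}+1/i$, so that $\delta_i\to0$ along $\omega$. Let $A_i$ be the two-sided annihilator of $(b_i-\delta_i)_+$ in $A$.

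The elements $k_i=\min(b_i/\delta_i,1)$ satisfy $\|k_in_i\|\le\|b_in_i\|/\delta_i\to0$, and $(1-k_i)A(1-k_i)\subseteq A_i$. Hence $\nu(F)\subseteq\prod_\omega A_i$, and $\nu$ lifts to c.p.c.\ order zero maps $\nu_i\colon F\to A_i$.

The range of $\nu_i$ is orthogonal to that of $(\gamma_i|_{q_iG_iq_i}-\delta_i)_+$. So together these define a c.p.c.\ order zero map $F\oplus q_iG_iq_i\to A$. Compose it with $(\sigma,\psi_i)$, where $(\psi_i)_i$ is a c.p.c.\ lift of $\psi$.
\end{proof}

\section{Absorption}\label{sec:absorb}

The extensions arising from graphs need not be full. We therefore work with a weakening of Elliott and Kucerovsky's notion of a purely large extension (\cite{EK01}).

\begin{definition}\label{def:vpl}
The extension is \emph{virtually purely large} if there is an ideal $A_1\lhd A$ with $A_1+J=A$ such that, writing $J_1=J\cap A_1$, we have $x\precsim a$ for all $a\in A_+\setminus J$, all $L\in\N$ and all $x\in\M_L(J_1)_+$.
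\end{definition}

\begin{proposition}\label{prop:full}
A full extension whose ideal $J$ is stable and has finite nuclear dimension is virtually purely large.
\end{proposition}

\begin{proof}
Take $A_1=A$. By \cite[Corollary~3.5]{Ro11} and \cite{KN06}, the extension is purely large, and so $x\precsim a$ for $x\in J_+$ and $a\in A_+\setminus J$ by \cite[Lemma~7]{EK01}. (These facts are collected in \cite{Ev22}.) Since $J$ is stable, every positive element of $\M_L(J)$ is Cuntz equivalent to an element of $J$.
\end{proof}

For the rest of this section, the extension is virtually purely large. The next lemma is an ultrapower version of the excision argument of Kirchberg and Elliott--Kucerovsky (\cite{EK01}).

\begin{lemma}\label{lem:dominate}
Let $C$ be a separable nuclear \Cs-algebra, and put $E=\M_L((J_1)_\omega)$. Let $\Theta\colon C\to A_\omega$ and $\rho\colon C\to E$ be $^*$-homomorphisms such that $\rho$ vanishes on $\ker(\pi_\omega\Theta)$. Then there is a contraction $v\in\M_{1,L}(A_\omega)$ with $v^*\Theta(d)v=\rho(d)$ for all $d\in C$.
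\end{lemma}

\begin{proof}
\emph{Step 1.} Let $a\in A_\omega$ and $x\in E$ be positive contractions with $\|\pi_\omega(a)\|=1$, and let $0<\epsilon<1$. We claim that $x\approx_{3\epsilon}v_0^*av_0$ for some $v_0\in\M_{1,L}(A_\omega)$ with $\|v_0\|\le2$.

Lift $a$ and $x$ to positive contractions $a_i$ and $x_i$. For $\omega$-almost all $i$, the element $t_i=(a_i-1+\epsilon)_+$ is not in $J$. So there is $r_i\in\M_{1,L}(A)$ with $r_i^*t_ir_i\approx_\epsilon x_i$. As $(1-a_i)t_i\le\epsilon t_i$, we can take $v_0=(t_i^{1/2}r_i)_i$.

\emph{Step 2.} Put $\bar C=C/\ker(\pi_\omega\Theta)$. Call a map $C\to E$ \emph{elementary} if it has the form
\begin{equation}\label{eq:elem}
d\mapsto\sum_{r,s=1}^k\xi(d_r^*dd_s)\,c_r^*c_s,
\end{equation}
where $d_r\in C$, $c_r\in E$, and $\xi$ is a pure state of $\bar C$, regarded as a state of $C$. We claim that $\rho$ is a point-norm limit of finite sums of elementary maps.

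Since $\rho$ factors through the nuclear algebra $\bar C$, it is a limit of compositions of c.p.\ maps $\alpha\colon\bar C\to\M_k$ and $\beta\colon\M_k\to E$. Factorising the positive matrix $[\beta(e_{rs})]$ as $X^*X$ exhibits $\beta$ as a finite sum of maps $[t_{rs}]\mapsto\sum_{r,s}t_{rs}c_r^*c_s$. The map $\alpha$ corresponds to a positive functional on $\M_k(\bar C)$, which is a weak$^*$ limit of positive combinations of pure states. By Kadison transitivity, $\alpha$ is thus a limit of finite sums of maps $d\mapsto[\xi(d_r^*dd_s)]_{r,s}$. This proves the claim.

\emph{Step 3.} Fix an elementary map \eqref{eq:elem}, a finite subset of $C$, and $v'\in\M_{1,L}(J_\omega)$. We find $v\in\M_{1,L}(J_\omega)$ such that $v'^*\Theta(C)v=0$ and $v^*\Theta(\cdot)v$ approximates \eqref{eq:elem} arbitrarily well on the finite set.

By excision (\cite[Proposition~2.2]{AAP86}), there is a positive contraction $e\in C$, with norm one in $\bar C$, such that all the elements
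\[
ed_r^*dd_se-\xi(d_r^*dd_s)e^2
\]
with $d$ in the finite set are as small as we like in $\bar C$. Let $h$ be a cut-off for the algebra generated by $\Theta(C)$ and the entries of $v'$. Choose a positive contraction $x\in E$ that acts approximately as a unit on the $c_r$. Apply Step~1 to $x$ and $a=(1-h)^2\Theta(e^2)$, and put
\[
v=(1-h)\sum_s\Theta(d_se)\,v_0c_s .
\]
By \eqref{eq:cutoff}, $v^*\Theta(d)v$ is close to $\sum_{r,s}\xi(d_r^*dd_s)c_r^*v_0^*av_0c_s$, and hence to \eqref{eq:elem}. Also $v'^*\Theta(C)v=0$, because $(1-h)v'=0$.

\emph{Step 4.} Apply Step~3 to the summands from Step~2 one at a time, and add the resulting rows. The cross terms vanish, so $\rho$ is a point-norm limit of maps $v^*\Theta(\cdot)v$. Replace $v$ by $\Theta(e_0)v$, with $e_0$ taken from an approximate unit of $C$. Its squared norm is then close to $\|\rho(e_0^2)\|\le1$, so after rescaling we may take $v$ to be a contraction. The $\epsilon$-test now gives equality.
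\end{proof}

We combine this with the telescoping trick from Voiculescu's work on quasidiagonality (\cite{Vo91}).

\begin{proposition}\label{prop:absorb}
Let $w\in A_\omega$ and $z\in J_\omega$ be positive contractions commuting with $A$. Suppose that $zJ=0$, and that $\varphi\otimes b\mapsto\varphi(\pi_\omega(w))b$ is injective on $C_0(0,1]\otimes B$. Then for every $L\in\N$ there is a unitary $U\in\M_{L+2}((A^\sim)_\omega)$ such that
\[
U(wa\oplus za\oplus0_L)U^*\approx_{\|a\|/L}wa\oplus0_{L+1},\qquad a\in A .
\]
\end{proposition}

\begin{proof}
On $C=C_0(0,1]\otimes A$, define $^*$-homomorphisms by
\[
\Theta(\varphi\otimes a)=\varphi(w)a,\qquad\rho(\varphi\otimes a)=\bigoplus_{l=1}^L\varphi(lz/L)\,a .
\]
Since $A=A_1+J$ and $zJ=0$, we have $zA=zA_1\subseteq(J_1)_\omega$. So $\rho$ takes values in $\M_L((J_1)_\omega)$. It vanishes on $C_0(0,1]\otimes J=\ker(\pi_\omega\Theta)$.

Let $v$ be given by Lemma~\ref{lem:dominate}. For $d\in C$,
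\[
(\Theta(d)v-v\rho(d))^*(\Theta(d)v-v\rho(d))=-\rho(d)^*(1-v^*v)\rho(d),
\]
so both sides are zero. Hence $\Theta(d)v=v\rho(d)$ and $v^*v\rho(d)=\rho(d)$. It follows that $\Theta'(d)=\Theta(d)-v\rho(d)v^*$ satisfies $\Theta'(d)v=0$ and $v^*\Theta'(d)=0$. Therefore the unitary
\[
\begin{pmatrix}(1-vv^*)^{1/2}&v\\-v^*&(1-v^*v)^{1/2}\end{pmatrix}
\]
conjugates $\Theta'\oplus\rho$ to $\Theta\oplus0_L$.

Take $d=\mathrm{id}_{(0,1]}\otimes a$. Comparing diagonal entries gives $\rho(d)\oplus za\approx_{\|a\|/L}0\oplus\rho(d)$. Writing $\sim$ for conjugation by a unitary independent of $a$, we conclude that
\begin{align*}
wa\oplus za\oplus0_L&\sim\Theta'(d)\oplus\rho(d)\oplus za\\
&\approx_{\|a\|/L}\Theta'(d)\oplus0\oplus\rho(d)\sim wa\oplus0_{L+1}.\qedhere
\end{align*}
\end{proof}

\section{Nuclear dimension}\label{sec:main}

\subsection{The common setting}\label{sec:setting}
For Theorem~\ref{thm:sum} and Theorem~\ref{thm:max}(i),(ii), we may unitise $A$ and $B$ by (N2). So assume that they are unital. Let $m=\dn(J)$. Let $n=\dn(B)$, except in the proof of Theorem~\ref{thm:max}(i), where $n=\dr(B)$.

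Fix $0<\delta<1$ and a finite set $\cF\subseteq A$ of self-adjoint contractions. Take an $(n+1)$-coloured approximation of $B$, compose its incoming maps with $\pi$, and lift its order zero maps to $A$. This gives finite-dimensional algebras $F^j$, c.p.c.\ maps $\sigma^j\colon A\to F^j$ and c.p.c.\ order zero maps $\eta^j\colon F^j\to A$ with
\begin{equation}\label{eq:B}
\Big\|\pi\Big(a-\sum_{j=0}^n\eta^j\sigma^j(a)\Big)\Big\|\le\delta^2,\qquad a\in\cF .
\end{equation}
When $n=\dr(B)$, we can also arrange that
\begin{equation}\label{eq:dr}
\|\pi(\eta^j(1)a-\eta^j\sigma^j(a))\|\le\delta^2,\qquad a\in\cF,\ 0\le j\le n .
\end{equation}
To see this, take a sequence of decomposition rank approximations of $B$. Let $\vartheta^j\colon B\to B_\omega$ be the maps induced by the colours, and let $r^j\in B_\omega$ be given by the values of the $j$-th order zero maps at $1$. Then $\vartheta^j(1)\le r^j$ and $\sum_jr^j\le1=\sum_j\vartheta^j(1)$, so $r^j=\vartheta^j(1)$. Lemma~\ref{lem:RN} gives $\vartheta^j(b)=r^jb$, and a suitable term of the sequence satisfies \eqref{eq:B} and \eqref{eq:dr}.

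Finally, let $h$ be a cut-off for $A$, and put $D=C^*(A,h)\subseteq A_\omega$. Note that $h$ is central in $D$.

\subsection{The general bound}

\begin{proof}[Proof of Theorem \ref{thm:sum}]
Choose continuous functions $[0,1]\to[0,1]$, equal to $0$ at $0$ and to $1$ at $1$, whose values $e,f,g$ at $h$ satisfy $fe=e$ and $gf=f$. Apply Proposition~\ref{prop:ideal} with $c=g$. Define a c.p.c.\ map $T\colon A\to D$ by
\[
T(a)=ea+(1-e)\eta^0\sigma^0(a).
\]
We have $(1-g)T=(1-g)\eta^0\sigma^0$ and $gT=\sum_j\gamma^j\Psi^jT$. So \eqref{eq:cutoff} and \eqref{eq:B} give
\[
a\approx_{\delta^2}\sum_{j=1}^n(1-e)\eta^j\sigma^j(a)+\sum_{j=1}^m\gamma^j\Psi^jT(a)+\theta(a),\qquad a\in\cF,
\]
where $\theta=\gamma^0\Psi^0T+(1-g)\eta^0\sigma^0$. The first $n+m$ terms are monochrome by Lemma~\ref{lem:merge}. It suffices to approximate $\theta$ on $\cF$, within $4\delta$, by a monochrome map. We drop the superscript $0$.

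By \eqref{eq:oz}, the order zero map $\mu=\Psi\eta$ commutes with $y=\Psi(f)$. Use Proposition~\ref{prop:Lin} to form $q=[y>\delta]$. For $a\in\cF$, write $T(a)=d+\eta\sigma(a)$, where $d=e(a-\eta\sigma(a))$ is self-adjoint and has norm at most $2$. Since $d=fd$, we have $\Psi(d)=y\varrho_\Psi(d)$, and so $\|(1-q)\Psi(d)\|\le2\delta$. As $q$ commutes with $\mu(F)$, this gives
\[
\Psi T(a)\approx_{4\delta}q\Psi T(a)q+(1-q)\mu\sigma(a).
\]
Hence $\theta(a)\approx_{4\delta}\nu\sigma(a)+\gamma(q\Psi T(a)q)$, where
\[
\nu(t)=\gamma((1-q)\mu(t))+(1-g)\eta(t),\qquad t\in F .
\]
It remains to check the hypotheses of Lemma~\ref{lem:merge}.

Both summands of $\nu$ are c.p.\ order zero maps. By Proposition~\ref{prop:ideal}(b), the first equals $\gamma((1-q)\Psi(1))\eta(t)$. So if $t,t'\in F_+$ are orthogonal, the first summand at $t$ is orthogonal to the second summand at $t'$. Thus $\nu$ has order zero. It is contractive because $\nu(1)\le s+1-g\le1$.

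The element $\gamma(q)$ is orthogonal to $\gamma((1-q)\mu(1))$, since $\gamma$ has order zero. If $x$ is the inverse of $qy$ in $qGq$, then $\gamma(q)=\gamma(x\Psi(f))=\gamma(x\Psi(1))f$. So $\gamma(q)(1-g)=0$, and hence $\gamma(q)\nu(1)=0$.
\end{proof}

\subsection{Merging every colour}

\begin{proof}[Proof of Theorem \ref{thm:max}(i) and (ii)]
Let $N=\max(m,n)$. In view of \eqref{eq:WZ}, it is enough in both cases to show that $\dn(A)\le N$. Apply Proposition~\ref{prop:ideal} with $c=h$, and add zero algebras so that both families of approximations are indexed by $0\le j\le N$. The maps $\nu^j=(1-h)\eta^j\colon F^j\to D$ are c.p.c.\ order zero. By \eqref{eq:cutoff} and \eqref{eq:B},
\[
a\approx_{\delta^2}\sum_{j=0}^N\theta^j(a),\quad a\in\cF,\qquad\text{where }\theta^j=\gamma^j\Psi^j+\nu^j\sigma^j .
\]
We approximate each $\theta^j$ on $\cF$, within $7\delta$, by a monochrome map. Fix $j$, drop it from the notation, and put $y=\Psi(1)$.

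\smallskip
\emph{Proof of (i).} Put $r=\nu(1)$ and $\hat\nu=k(\nu)$, where $k(t)=\min(t/\delta,1)$. Thus $\hat\nu=\max(r,\delta)^{-1}\nu$, and \eqref{eq:cutoff} and \eqref{eq:dr} give
\begin{equation}\label{eq:thin}
\|\hat\nu(1)a-\hat\nu\sigma(a)\|\le\delta,\qquad a\in\cF .
\end{equation}
Apply Proposition~\ref{prop:Lin} to $\mu=\Psi\hat\nu$ and $y$, and form the orthogonal projections
\[
p=[y>\delta,\ \mu(1)>y/2],\qquad q=[y>\delta,\ \mu(1)\le y/2].
\]
Let $x$ be the inverse of $p\mu(1)$ in $pGp$. It commutes with $y$ and $\mu(F)$, and $\|xy\|\le2$.

Let $a\in\cF$. By \eqref{eq:oz},
\[
\mu(1)\Psi(a)-y\,\mu\sigma(a)=y\,\Psi\big(\hat\nu(1)a-\hat\nu\sigma(a)\big).
\]
Multiplying on the left by $x$ and using \eqref{eq:thin}, we get $p\Psi(a)\approx_{2\delta}xy\,\mu\sigma(a)$. The right-hand side lies in $pGp$, so $\|q\Psi(a)p\|=\|p\Psi(a)q\|\le2\delta$. Also $\|(1-p-q)\Psi(a)\|\le\delta$, since $\Psi(a)=y\varrho_\Psi(a)$. Altogether,
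\[
\Psi(a)\approx_{6\delta}xy\,\mu\sigma(a)+q\Psi(a)q .
\]
Hence $\theta(a)\approx_{7\delta}\nu'\sigma(a)+\gamma(q\Psi(a)q)$, where
\[
\nu'(t)=(\nu-\delta)_+(t)+\gamma(xy\,\mu(t)),\qquad t\in F .
\]
Again we check the hypotheses of Lemma~\ref{lem:merge}. Proposition~\ref{prop:ideal}(b) gives
\[
\gamma(xy\,\mu(t))=\gamma(xy^2)\hat\nu(t)=\hat\nu(t)\gamma(xy^2).
\]
Put $d=(r-\delta)_+$, so that $(\nu-\delta)_+=d\hat\nu$. Then $\nu'=(d+\gamma(xy^2))\hat\nu$ is the product of an order zero map and a positive element commuting with its range. So $\nu'$ is c.p.\ order zero. It is contractive because
\[
\nu'(1)=d+\gamma(py)\le(1-h)+s\le1 .
\]

We have $\gamma(py)\gamma(q)=0$, since $py$ and $q$ are orthogonal. From $d\hat\nu(1)=d$ and \eqref{eq:oz}, we get $\Psi(d)(y-\mu(1))=0$. As $q(y-\mu(1))\ge\frac\delta2q$, it follows that $\Psi(d)q=0$. If $x'$ is the inverse of $qy$ in $qGq$, then
\[
d\gamma(q)=d\gamma(\Psi(1)x')=\gamma(\Psi(d)x')=0 .
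\]
Thus $\nu'(1)\gamma(q)=0$, as required.

\smallskip
\emph{Proof of (ii).} Here we may take $\gamma$ to be a $^*$-homomorphism. Apply Proposition~\ref{prop:Lin} to $\mu=\Psi\nu$ and $y$, and put $q=[y>\delta]$. Let $x$ be the inverse of $qy$ in $qGq$. It commutes with $\mu(F)$, so Proposition~\ref{prop:ideal}(b) gives
\[
\gamma(q)\nu(t)=\gamma(x\mu(t))=\nu(t)\gamma(q),\qquad t\in F .
\]
Since $\gamma(q)$ is a projection, $\nu'=(1-\gamma(q))\nu$ is a c.p.c.\ order zero map orthogonal to $\gamma(q)$.

Define a c.p.\ map $\psi\colon A\to qGq$ by $\psi(a)=q\Psi(a)q+x\,\mu\sigma(a)$. By Proposition~\ref{prop:ideal}(c), $\mu(1)\le\Psi(1-h)\le y-y^2$. Hence
\[
\psi(1)\le qy+x^{1/2}(y-y^2)x^{1/2}=q,
\]
and $\psi$ is contractive. For $a\in\cF$ we have $\|(1-q)\Psi(a)\|\le\delta$, so $\theta(a)\approx_{2\delta}\nu'\sigma(a)+\gamma\psi(a)$. This last map is monochrome by Lemma~\ref{lem:merge}.
\end{proof}

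\subsection{Virtually purely large extensions}
We now leave the setting of Section~\ref{sec:setting}. In particular, $A$ need not be unital.

\begin{theorem}\label{thm:vpl}
If $0\to J\to A\to B\to0$ is virtually purely large, then $\dn(A)\le\max(\dn(J),\fdn(B))$.
\end{theorem}

\begin{proof}
Let $N$ be the right-hand side, which we may assume to be finite. Take $\vartheta^0,\dots,\vartheta^N$ as in Definition~\ref{def:fdim}. As before, lift the order zero maps in their factorisations. This gives c.p.c.\ maps $\sigma_i^j\colon A\to F_i^j$ and c.p.c.\ order zero maps $\eta_i^j\colon F_i^j\to A$ such that $\theta^j=(\eta^j_i\sigma^j_i)_i$ satisfies $\pi_\omega\theta^j=\vartheta^j\pi$.

Evaluate $\vartheta^0$ on an approximate unit, and apply Lemma~\ref{lem:RN} and the $\epsilon$-test. This gives a positive contraction $u\in B_\omega$ with $ub=bu=\vartheta^0(b)$ for all $b\in B$. By hypothesis, $\varphi\otimes b\mapsto\varphi(u)b$ is injective on $C_0(0,1]\otimes B$. Let $\hat u\in A_\omega$ be a positive contraction lifting $u$.

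Fix continuous functions $f,g\colon[0,1]\to[0,1]$ such that $g=0$ on $[0,\frac13]$, $g=1$ on $[\frac12,1]$, $f=0$ on $[0,\frac12]$ and $f=1$ on $[\frac23,1]$. Choose a cut-off $h=(h_i)_i$ for the algebra generated by $A$, $\hat u$ and the ranges of the $\theta^j$.

We can arrange that each $(1-g(h_i))\eta_i^j$ is within $1/i$ of a c.p.c.\ order zero map into $\overline{(1-g(h_i))A(1-g(h_i))}$. Indeed, fix $i$ and $j$. The maps $(1-g(k_\lambda))\eta_i^j$, $\lambda\in\N$, induce an order zero map into the product of the corresponding hereditary subalgebras modulo null sequences. This map lifts, so it suffices to take $\lambda(i)$ large in Section~\ref{sec:cutoff}.

From now on, we identify functions on $[0,1]$ with their values at $h$. Apply Proposition~\ref{prop:ideal} with $D=C^*(1,A,\hat u,h)$, $m=N$ and $c_i=f(h_i)$. Since $f(h_i)$ and $1-g(h_i)$ are orthogonal, the maps
\[
\phi^j(a)=s^ja+(1-g)\theta^j(a),\qquad0\le j\le N,
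\]
are monochrome. Put
\[
w_0=s^0+(1-g)\hat u,\qquad w_1=w_0+(g-f).
\]
These are positive contractions that lift $u$ and commute with $h$. By \eqref{eq:cutoff}, they commute with $A$, and for $a\in A$ we have
\begin{equation}\label{eq:decomp}
w_0a=\phi^0(a),\qquad a=w_1a+\sum_{j=1}^N\phi^j(a).
\end{equation}
It remains to compare $w_1$ with $w_0$.

Choose continuous functions $\chi,\beta\colon[0,1]\to[0,1]$ with $\chi(0)=\chi(1)=0$, $\chi=1$ on $[\frac14,\frac34]$, $\beta=0$ outside $[\frac14,\frac34]$, and $\beta=1$ on $[\frac13,\frac23]$. Put $z_k=\chi w_k$ for $k=0,1$. Then $z_k\in J_\omega$ and $z_kJ=0$, and $z_1=z_0+(g-f)$. The unitary
\[
R=\begin{pmatrix}(1-\beta^2)^{1/2}&-\beta\\ \beta&(1-\beta^2)^{1/2}\end{pmatrix}
\]
commutes with the diagonal copy of $A$. It also commutes with $w_0\oplus z_0=w_0(1\oplus\chi)$, because $\chi=1$ wherever $\beta\ne0$. Since $\beta=1$ on the support of $g-f$, it conjugates $(g-f)\oplus0$ to $0\oplus(g-f)$. Therefore
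\begin{equation}\label{eq:rotate}
R(w_1a\oplus z_0a)R^*=w_0a\oplus z_1a,\qquad a\in A .
\end{equation}

Let $L\in\N$. Apply Proposition~\ref{prop:absorb} to $(w_1,z_0)$ and to $(w_0,z_1)$. Together with \eqref{eq:rotate}, this gives a unitary $U\in\M_{L+2}((A^\sim)_\omega)$ with
\[
w_1a\oplus0_{L+1}\approx_{2\|a\|/L}U(w_0a\oplus0_{L+1})U^*,\qquad a\in A .
\]
By \eqref{eq:decomp},
\[
a\oplus0_{L+1}\approx_{2\|a\|/L}U(\phi^0(a)\oplus0_{L+1})U^*+\sum_{j=1}^N\phi^j(a)\oplus0_{L+1}.
\]
Lift $U$ to a sequence of unitaries. As $L$ was arbitrary, the corner embedding $A\to A\otimes\K$ has nuclear dimension at most $N$. By (N3), $\dn(A)\le N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}(iii)]
The inequality follows from Proposition~\ref{prop:full} and Theorem~\ref{thm:vpl}. If $B$ is non-zero, nuclear and $\cO_\infty$-stable, then $\dn(B)=\fdn(B)=1$, and equality follows from \eqref{eq:WZ}.
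\end{proof}

\section{Type I algebras and graph algebras}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{cor:typeI}]
A composition series $(B_\alpha)$ with continuous trace subquotients exists by \cite[Theorem~6.2.11]{Pe79}. By \cite[Corollary~2.10]{WZ10}, the decomposition rank and the nuclear dimension of $B_{\alpha+1}/B_\alpha$ both equal the dimension of its spectrum. Let $n$ be the supremum of these numbers, so that $n\le\dn(B)$ by (N1).

Given an extension with quotient $B$, transfinite induction shows that
\[
\dn(\pi^{-1}(B_\alpha))\le\max(\dn(J),n)\qquad\text{for all }\alpha .
\]
Successor steps use Theorem~\ref{thm:max}(i), and limit steps use (N1). Hence $\dn(A)\le\max(\dn(J),n)$, which gives \eqref{eq:max}. Taking $J=0$ gives $\dn(B)=n$.
\end{proof}

For graph algebras we follow the conventions of \cite{BPRS}. Thus $C^*(E)$ is generated by vertex projections $p_v$ and partial isometries $s_e$ with $s_e^*s_e=p_{r(e)}$ and $s_es_e^*\le p_{s(e)}$. As in \cite{EFS26}, we reduce to finite graphs and argue by induction. Our induction removes a quotient at each step, rather than an ideal.

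\begin{proof}[Proof of Corollary \ref{cor:graph}]
The generators belonging to a finite subgraph of $E$ generate a quotient of the Toeplitz algebra of that subgraph. This Toeplitz algebra is itself the \Cs-algebra of a finite graph (\cite[Theorem~3.7]{MT04}). By (N1), we may therefore assume that $E$ is finite. We use induction on the number of vertices, the empty graph being trivial.

Put $A=C^*(E)$. Choose a strongly connected component $V\subseteq E^0$ that receives no edge from outside $V$. Then $H=E^0\setminus V$ is hereditary, and its vertex projections generate the ideal
\[
J=\overline{\mathrm{span}}\{s_\mu s_\nu^*:r(\mu)=r(\nu)\in H\}.
\]
This ideal is Morita equivalent to the \Cs-algebra of the subgraph on $H$, so $\dn(J)\le1$ by induction. If $V$ supports an edge, then $H$ is saturated and $B=A/J$ is the \Cs-algebra of the subgraph on $V$. (For both statements, see \cite[Theorem~4.1]{BPRS}.)

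If $V$ supports no edge, then $B$ is $0$ or $\mathbb{C}$. If the subgraph on $V$ is a single cycle, then $B\cong\M_k(C(\mathbb{T}))$ for some $k$. In these cases $\dr(B)\le1$, and Theorem~\ref{thm:max}(i) gives $\dn(A)\le1$.

In the remaining case, $B$ is a unital Kirchberg algebra (\cite[Section~5]{BPRS}). It is then $\cO_\infty$-stable, so $\fdn(B)=1$. By Theorem~\ref{thm:vpl}, it suffices to show that the extension is virtually purely large.

Fix $v\in V$, and let $A_1$ be the ideal of $A$ generated by $p_v$. Then $A_1+J=A$, as $B$ is simple. There are two distinct first-return paths at $v$, so $p_v$ is properly infinite in $A$. Hence $x\precsim p_v$ for every $x\in\M_L(A_1)_+$ (\cite[Proposition~3.5]{KR00}).

Now let $a\in A_+\setminus J$. Since $B$ is simple and purely infinite, there is $b\in A$ with $b^*ab-p_v\in J$. Let $\lambda$ be a return path at $v$; all of its vertices lie in $V$. A path $\mu$ with $r(\mu)\in H$ is not an initial segment of any power of $\lambda$, so $(s_\lambda^k)^*s_\mu=0$ for large $k$. Thus $(s_\lambda^k)^*y\to0$ for all $y\in J$, and consequently
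\[
(bs_\lambda^k)^*a(bs_\lambda^k)\longrightarrow p_v .
\]
So $x\precsim p_v\precsim a$ for all $x\in\M_L(A_1)_+$, as required.
\end{proof}

\end{document}
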